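\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\epsilon}
\newcommand{\de}{\partial}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\one}{\mathbf 1}

\title[Vortex bursts at fixed viscosity]{Vortex bursts at fixed viscosity: nonuniqueness from a point vortex for the hypodissipative Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

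\begin{document}

\begin{abstract}
The planar Navier--Stokes equations have exactly one solution for each finite measure taken as initial vorticity. We show that this theorem of Gallay--Wayne and Gallagher--Gallay fails if the Laplacian is replaced by $(-\Delta)^s$ with any $s\in(0,1)$, or by an operator that is weaker only by a power of a logarithm. For every viscosity, a point vortex of any strength can split into any expanding Gr\"obli triangle with the same total circulation. The solutions are unforced, global, smooth for positive times, and have vorticity bounded in $L^1$. We also find the exact threshold for uniqueness. There is one solution whose $L^1$ norm never exceeds the modulus of the circulation, and there is a continuum of solutions once any excess is allowed.
\end{abstract}

\maketitle

\section{Introduction}

A point vortex is the simplest singular state of a planar fluid, and its evolution depends on whether viscosity is present. For the Navier--Stokes equations, solutions with a finite measure as initial vorticity were constructed by Cottet \cite{Cot} and by Giga, Miyakawa and Osada \cite{GMO}. Uniqueness was at first known only for atoms that are small compared with the viscosity. Gallay and Wayne \cite{GW} proved that the Lamb--Oseen vortex is the only solution issued from a Dirac mass of any size, see also \cite{GGL}, and Gallagher and Gallay \cite{GG} then treated all finite measures. In an ideal fluid, on the contrary, a point vortex can split. The self-similar three-vortex motions of Gr\"obli \cite{Gro,Aref} emerge from a single point, and Grotto and Pappalettera \cite{GP} used these \emph{bursts} to obtain nonunique weak Euler solutions.

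A Gr\"obli triangle has size $\sqrt t$, which is also the rate at which viscosity spreads its vortices. Dolce and Tirotta \cite{DT} recently exploited this coincidence. The ratio between core size and separation, which they call the \emph{effective aspect ratio}, does not grow during the expansion, and the linearized point vortex dynamics is neutral in logarithmic time. This allowed them to follow the triangle over times that are stretched exponential in the Reynolds number, and to obtain the burst as an inviscid limit from data depending on the viscosity. Inviscid counterparts of the expansion are studied in \cite{IM,Zba}. At fixed viscosity the burst cannot occur, by the uniqueness theorem.

We ask here whether the uniqueness theorem survives when the dissipation is weakened. To our knowledge this was open for every fractional power of the Laplacian below one. The known nonuniqueness results for hypodissipative fluids either produce rough solutions by convex integration \cite{CDD,LQ} or require an external force \cite{AC}. Large self-similar solutions of the unforced planar problem were constructed in \cite{HS}, where their nonuniqueness is left open. The recent counterexamples \cite{Choi,Coi,HQSZ} concern the Euler equations. None of these works applies to the class of \cite{GW,GG}, which consists of unforced solutions that are smooth for $t>0$ and have vorticity bounded in $L^1$.

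The answer is negative, and the reason is the mechanism of \cite{DT}. If the dissipation is weaker than the Laplacian, the effective aspect ratio tends to zero as $t\to0$. We show that the triangle can then be followed over \emph{infinitely many} units of logarithmic time, from $t=0$ to a positive time.

\subsection{Mathematical setting}
We study the equation
\begin{equation}\label{eq:NS}
\de_t\omega+u\cdot\nabla\omega+L\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},
\end{equation}
on $\R^2\times(0,\infty)$. The dissipation, which includes the viscosity coefficient, is
\[
Lf(x)=\frac12\int_{\R^2}\big(2f(x)-f(x+y)-f(x-y)\big)J(y)\dd y .
\]
Here $J\geq0$ is radial, nonincreasing and not identically zero, with $\int\min(1,|y|^2)J\dd y<\infty$. We assume that the symbol $\psi(k)=\int(1-\cos k\cdot y)J(y)\dd y$ satisfies, for some $c,C,\sigma>0$,
\begin{align}
&\psi(\lambda k)\geq c\lambda^\sigma\psi(k)&&\text{for }\lambda\geq1,\ |k|\geq1,\tag{H1}\label{H1}\\
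&\psi(k)\leq C|k|^2(\log|k|)^{-60}&&\text{for }|k|\geq2.\tag{H2}\label{H2}
\end{align}
The main example is $L=\nu(-\Delta)^s$, with $\nu>0$ and $0<s<1$. A second one is
\[
J(y)=\nu|y|^{-4}\big(\gamma+\log(1/|y|)\big)^{-\gamma-1}\one_{|y|<1},\qquad\gamma\geq60,
\]
for which $\psi(k)$ is comparable to $|k|^2/(\log|k|)^\gamma$ at high frequencies. We use the notion of solution of \cite{GW,GG}.

\begin{definition}\label{def:sol}
Let $\mu$ be a finite measure. A \emph{solution with datum $\mu$} is a distributional solution $\omega\in C((0,\infty);L^1\cap L^\infty)$ of \eqref{eq:NS} such that $\sup_{t>0}\|\omega(t)\|_{1}<\infty$ and $\omega(t)\to\mu$ weakly-$*$ as $t\to0$.
\end{definition}

Such solutions are smooth for $t>0$, see Lemma \ref{lem:reg}. Let $p_t$ be the kernel of $e^{-tL}$. Since it is radial, $\Gamma p_t$ is a solution with datum $\Gamma\delta_0$. It plays the role of the Lamb--Oseen vortex.

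We identify $\R^2$ with $\C$. An \emph{expanding Gr\"obli triangle} consists of nonzero circulations $\Gamma_1,\Gamma_2,\Gamma_3$, distinct points $n_1,n_2,n_3$ and a number $\beta\in\R$ such that
\begin{equation}\label{eq:Grobli}
\sum_{i<j}\Gamma_i\Gamma_j=0,\qquad \sum_{j\neq i}\Gamma_jK(n_i-n_j)=An_i,\qquad A:=\tfrac12+\ii\beta .
\end{equation}
Then $z_i(t)=t^{A}n_i$ solves the Helmholtz--Kirchhoff system for $t>0$. For any three nonzero circulations satisfying the first condition, there are $n_i$ and $\beta$ satisfying the second one, see \cite{Aref} or \cite[Section 2.1]{DT}.

The strength of the dissipation at the scale of the triangle is measured by
\begin{equation}\label{eq:delta}
\delta(t):=\int_{\R^2}\min(t,|y|^2)J(y)\dd y,\qquad \eps(t):=\delta(t)^{1/20}.
\end{equation}
The effective aspect ratio is at most $\sqrt{\delta(t)}$, which tends to zero with $t$. For $L=\nu(-\Delta)^s$ one has $\delta(t)=c_s\nu t^{1-s}$.

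\subsection{Main results}
Assumptions \eqref{H1} and \eqref{H2} are in force throughout the paper.

\begin{theorem}\label{thm:main}
Let $\Gamma\neq0$.
\begin{enumerate}
\item[(i)] The only solution with datum $\Gamma\delta_0$ and $\sup_t\|\omega(t)\|_1\leq|\Gamma|$ is $\Gamma p_t$.
\item[(ii)] For every $M>|\Gamma|$ there is a continuum of solutions with datum $\Gamma\delta_0$ and $\sup_t\|\omega(t)\|_1\leq M$. No two of them differ by a rotation.
\end{enumerate}
\end{theorem}

Part (ii) follows from a more precise statement, which also allows for a background vorticity.

\begin{theorem}\label{thm:burst}
Fix an expanding Gr\"obli triangle, set $\Gamma=\sum_i\Gamma_i$, and let $\omega^{\rm in}\in L^1\cap L^\infty$. There exist $T,C>0$ and a solution with datum $\Gamma\delta_0+\omega^{\rm in}$ of the form $\omega=\omega_b+\sum_i\Gamma_i\omega_i$, where
\[
\|\omega_b(t)\|_q\leq\|\omega^{\rm in}\|_q\quad(q=1,\infty),\qquad\omega_i(t)\geq0,\qquad\|\omega_i(t)\|_1\leq1
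\]
for all $t>0$, and
\begin{equation}\label{eq:conc}
\int_{|x-z_i(t)|\leq C\eps(t)\sqrt t}\omega_i(x,t)\dd x\geq1-C\eps(t)^{17}\qquad\text{for }0<t\leq T.
\end{equation}
The solution is a limit of smooth solutions with data in $C_c^\infty$.
\end{theorem}

\begin{remark}
There is no condition on the size of $\Gamma$ or of the viscosity, because the effective Reynolds number $|\Gamma|/\delta(t)$ diverges as $t\to0$. Different triangles give different solutions, so uniqueness fails for all the data in Theorem \ref{thm:burst}. These data have infinite energy, and we make no claim about Leray--Hopf solutions.
\end{remark}

\begin{remark}
For $L=-\nu\Delta$ and every $M$, the only solution with datum $\Gamma\delta_0$ is the Lamb--Oseen vortex \cite[Proposition 1.3]{GW}. Within the family $\nu(-\Delta)^s$, $0<s\leq1$, uniqueness therefore holds exactly when $s=1$. It is also destroyed by a logarithmic weakening of the dissipation, whereas global regularity at the critical exponent in three dimensions tolerates a mild one \cite{Tao}. We have not optimized the exponent $60$. The formal drift of order $\delta^2$ discussed in \cite{DT} suggests that the natural condition for a burst is $\int_0\delta(t)^2\dd t/t<\infty$. We do not prove this.
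\end{remark}

\subsection{The burst as an inviscid limit with a fixed datum}
In \cite{DT} the initial vortices must be separated by a distance depending on $\nu$. With fractional dissipation the datum can be kept fixed.

\begin{corollary}\label{cor:limit}
Fix $s\in(0,1)$ and an expanding Gr\"obli triangle with total circulation $\Gamma$. For each $\nu>0$ there is a solution $\omega^\nu$ for $L=\nu(-\Delta)^s$, with datum $\Gamma\delta_0$, such that $\omega^\nu(t)\to\sum_i\Gamma_i\delta_{z_i(t)}$ weakly-$*$ as $\nu\to0$, uniformly on bounded time intervals.
\end{corollary}

\subsection{Main ideas}
We start from three small radial vortices placed at $z_i(t_0)$, and we prove \eqref{eq:conc} with constants independent of $t_0$. In the time $\tau=\log t$ the interval $[t_0,T]$ becomes arbitrarily long, so a Gr\"onwall inequality with a constant of order one is useless. For the centers of the vortices this is not an obstacle: as in \cite{DT}, their linearized motion is neutral. The cores need a new argument, because the analysis of \cite{DT} rests on the stability theory of the Gaussian profile.

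\smallskip
$\diamond$ \emph{First difficulty: the strain may spread the cores.} We rule this out with the energy, in the spirit of Turkington \cite{Tur}. By the first condition in \eqref{eq:Grobli}, the interaction energy of the triangle does not change as it expands. By a rearrangement inequality, each vortex dissipates at most as much energy as a radial vortex would. The self-energies thus stay close to their largest possible values, and this forces concentration. No information on the linearization at $p_t$ is needed.

\smallskip
$\diamond$ \emph{Second difficulty: the vortices may exchange vorticity.} The kernel $p_t$ can have heavy tails, so some exchange does occur. Following Meyer \cite{Mey}, we separate the vorticity that has made a long jump from the rest. The first part is diffuse and induces a small velocity. The second part is confined by an iteration of the type used in \cite{Mar,ISG}. We run this iteration on the closed streamlines around each vortex instead of on circles. The strain then drops out, and the expansion contributes a term with a favorable sign.

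\smallskip
The two arguments are coupled by a bootstrap. Part (i) of Theorem \ref{thm:main} is independent of it. Its proof adapts the rearrangement argument of \cite{GGL} to kernels that may have no second moment.

\subsection{Notations and conventions}
We write $\|\cdot\|_q$ for the norm of $L^q(\R^2)$. Implicit constants depend on $J$, on the triangle and on $\omega^{\rm in}$, but never on $t_0$, $t$ or $T$. The time $T$ is small and will be decreased finitely many times. We often use the bound
\begin{equation}\label{eq:BS}
\|K*f\|_\infty\lesssim\|f\|_1^{1/2}\|f\|_\infty^{1/2}
\end{equation}
and the symmetrization \cite{Sch}
\begin{equation}\label{eq:sym}
\int(K*f)\cdot\nabla\varphi\,f=\frac12\iint K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big)f(x)f(y)\dd x\dd y=O\big(\|\nabla^2\varphi\|_\infty\|f\|_1^2\big).
\end{equation}

\section{The expanding triangle}

For $\xi\in\C^3$ with distinct entries, let $V_i(\xi)=\sum_{j\neq i}\Gamma_jK(\xi_i-\xi_j)$. In the variables $\xi=t^{-A}x$ and $\tau=\log t$, the point vortex system reads $\xi'=V(\xi)-A\xi$, and $n=(n_1,n_2,n_3)$ is an equilibrium.

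\subsection{Linearized motion of the centers}
Let $\mathfrak B=DV(n)-A$, viewed as a real-linear map on $\C^3$. Its spectrum is computed in \cite{Aref} and \cite[Lemma 2.1]{DT}. We give a short proof based on symmetries.

\begin{lemma}\label{lem:B}
For $\tau\geq0$ one has $\|e^{\tau\mathfrak B}\|\lesssim1+\tau$.
\end{lemma}

\begin{proof}
By translation invariance, $\mathfrak B$ acts as $-A$ on $\C(1,1,1)$, with eigenvalues $-\frac12\pm\ii\beta$. Since $V(c\xi)=V(\xi)/\bar c$, we have $\mathfrak B(cn)=-2\operatorname{Re}(c)An$. Thus $\mathfrak B$ has the eigenvalues $0$ and $-1$ on $\C n$. Let $Z$ be the sum of these two invariant planes.

The function $\mathcal H(\xi)=\sum_{i<j}\Gamma_i\Gamma_j\log|\xi_i-\xi_j|$ is conserved by $V$. It is invariant under translations and, by \eqref{eq:Grobli}, under $\xi\mapsto c\xi$. Hence $D\mathcal H(n)$ vanishes on $Z$, and $D\mathcal H(\xi)(V(\xi)-A\xi)\equiv0$. Differentiating at $n$ gives $D\mathcal H(n)\mathfrak B=0$. Moreover $D\mathcal H(n)\neq0$, because $V(n)\neq0$. Therefore $0$ is an eigenvalue of $\mathfrak B$ on $\C^3/Z$. Finally $V$ is divergence free, so $\operatorname{tr}\mathfrak B=-3$, and the last eigenvalue is $-1$. Thus $0$ is a double eigenvalue and all the others have negative real part.
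\end{proof}

\subsection{Streamlines near a vortex}
In the same variables, a passive particle is moved by the field
\[
W(\xi)=\sum_{j=1}^3\Gamma_jK(\xi-n_j)-A\xi .
\]

\begin{lemma}\label{lem:R}
There are $r_*>0$ and functions $R_i$ on $B(n_i,r_*)$, smooth away from $n_i$, such that the balls $B(n_i,4r_*)$ are disjoint and, with $\zeta=\xi-n_i$,
\[
\tfrac12|\zeta|\leq R_i\leq2|\zeta|,\qquad|\nabla R_i|\leq2,\qquad|\nabla^2R_i|\lesssim|\zeta|^{-1},\qquad W\cdot\nabla R_i\leq0 .
\]
\end{lemma}

\begin{proof}
The field $W+\zeta/2-\Gamma_iK(\zeta)$ is smooth and divergence free near $\zeta=0$, and it vanishes there by \eqref{eq:Grobli}. It can be written as $\nabla^\perp H$ with $H$ smooth and $H=O(|\zeta|^2)$. Set $R_i=|\zeta|\exp(2\pi H/\Gamma_i)$. Then $W+\zeta/2=\frac{\Gamma_i}{2\pi}\nabla^\perp\log R_i$, so that
\[
W\cdot\nabla R_i=-\tfrac12\zeta\cdot\nabla R_i=-\tfrac12R_i\big(1+O(|\zeta|^2)\big).
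\]
All the claims follow for $r_*$ small.
\end{proof}

\section{Properties of the dissipation}

\subsection{Length scales}
Let $h(r)=\int\min(1,|y|^2/r^2)J(y)\dd y$, so that $\delta(t)=th(\sqrt t)$. The average of $1-\cos k\cdot y$ over the directions of $y$ is comparable to $\min(1,|k|^2|y|^2)$. Hence $\psi(k)$ is comparable to $h(1/|k|)$. Using also that $r^2h(r)$ is nondecreasing, we get from \eqref{H1} and \eqref{H2}
\begin{equation}\label{eq:h}
\theta^{-\sigma}h(r)\lesssim h(\theta r)\leq\theta^{-2}h(r)\quad(0<\theta,r\leq1),\qquad t\lesssim\delta(t)\lesssim|\log t|^{-60}\quad(t\leq\tfrac12).
\end{equation}
The function $\delta$ is $C^1$ and nondecreasing, and $h$ is a decreasing bijection of $(0,\infty)$. We define the \emph{core size} $\ell(t)$ by $t\,h(\ell(t))=1$.

\begin{lemma}\label{lem:scales}
The kernel $p_t$ is a radial nonincreasing probability density. For small $t$, all $r>0$ and each $q\geq1$,
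\begin{gather}
\eps^{20/\sigma}\sqrt t\lesssim\ell(t)\leq\eps^{10}\sqrt t,\qquad\ell(2t)\lesssim\ell(t),\label{eq:ell}\\
\|p_t\|_\infty\lesssim\ell(t)^{-2},\qquad\int_{|x|>r}p_t\dd x\lesssim t\,h(r),\label{eq:p}\\
\eps(t)|\log t|\lesssim1,\qquad\int_0^t\Big(1+\log\frac t{t'}\Big)\eps(t')^q\,\frac{{\rm d}t'}{t'}\lesssim\eps(t)^{q-1}.\label{eq:int}
\end{gather}
\end{lemma}

\begin{proof}
For integrable $J$, the measure $p_t$ is a mixture of $\delta_0$ and of convolution powers of $J$, which are radial and nonincreasing. The general case follows by approximation \cite{Wat}. The bounds \eqref{eq:ell} follow from \eqref{eq:h}. By \eqref{H1} we have $t\psi(k)\gtrsim(\ell|k|)^\sigma$ for $|k|\geq1/\ell$, which gives the first bound in \eqref{eq:p} by Fourier inversion. For the second, test $\de_tp+Lp=0$ with $\varphi(x/r)$, where $0\leq\varphi\leq1$ is smooth, $\varphi(0)=0$ and $\varphi=1$ outside $B(0,1)$. One has $\|L[\varphi(\cdot/r)]\|_\infty\lesssim h(r)$. Finally, \eqref{eq:int} holds because $\eps(t')^q\lesssim\eps(t)^{q-1}|\log t'|^{-3}$ for $t'\leq t$.
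\end{proof}

\subsection{Solutions with bounded vorticity}

\begin{lemma}\label{lem:reg}
For each datum in $L^1\cap L^\infty$, equation \eqref{eq:NS} has a unique global solution bounded in $L^1\cap L^\infty$. It is continuous in $L^1$, its $L^q$ norms do not increase, and it is smooth if the datum belongs to $C_c^\infty$. In general $\|\omega(t)\|_{H^k}$ is bounded for $t\geq t_1>0$ in terms of $k$, $t_1$ and the $L^1\cap L^\infty$ norm of the datum.
\end{lemma}

\begin{proof}
The operator $L$ is nonnegative and satisfies the maximum principle, so Yudovich's theory applies without change. In the $H^k$ energy estimate, the terms in which $u$ carries at least two derivatives are bounded by $C\|\omega\|_\infty\|\omega\|_{H^k}^2$, by the Gagliardo--Nirenberg inequalities. The remaining ones are bounded by $C\|\nabla u\|_q\|\nabla^k\omega\|_{2q'}^2\lesssim\|\omega\|_{H^{k+\sigma/4}}^2$ for $q$ large. Since $\psi(k)\gtrsim|k|^\sigma$ at high frequencies, interpolation with $L^2$ gives
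\[
\frac{\rm d}{{\rm d}t}\|\omega\|_{H^k}^2+c\|\omega\|_{H^k}^{2+\sigma/k}\leq C,
\]
and the bounds follow.
\end{proof}

\subsection{Comparison with the radial vortex}
For a set $E$, let $E^*$ be the centered disk with the same area. Given $f\geq0$ and a radial nonincreasing $P$, we write $f\prec P$ if $\int_Ef\leq\int_{E^*}P$ for all $E$. If $f\prec P$ and $G\geq0$ is radial and nonincreasing, the Riesz rearrangement inequality \cite[Theorem 3.7]{LL} and the layer cake formula give
\begin{equation}\label{eq:Riesz}
G*f\prec G*P,\qquad\iint G(x-y)f(x)f(y)\dd x\dd y\leq\iint G(x-y)P(x)P(y)\dd x\dd y .
\end{equation}
The next lemma is the nonlocal version of the comparison principle used in \cite{GGL}.

\begin{lemma}\label{lem:comp}
Let $u$ be smooth, bounded and divergence free, with bounded derivatives. Let $S(t,t')$ be the solution operator of $\de_tw+u\cdot\nabla w+Lw=0$. If $w\prec P$, then $S(t,t')w\prec p_{t-t'}*P$. In particular $S(t,t')w\prec\|w\|_1\,p_{t-t'}$ for every integrable $w\geq0$.
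\end{lemma}

\begin{proof}
By Trotter's formula, $S(t,t')w$ is a limit of functions obtained by alternating area preserving changes of variables with convolutions by $p_{(t-t')/N}$, $N$ times each. The first operation preserves $w\prec P$, and the second is covered by \eqref{eq:Riesz}. The relation $\prec$ passes to the limit. For the last claim take $P=w^*$, the symmetric decreasing rearrangement, and note that $p_{t-t'}*w^*\prec\|w\|_1p_{t-t'}$.
\end{proof}

\section{The approximating solutions}

Fix $t_0\in(0,T)$. Let $b$ be a smooth radial nonincreasing probability density, supported in $B(0,\ell(t_0))$, with $\|b\|_\infty\lesssim\ell(t_0)^{-2}$. Let $\omega^{\rm in}_{t_0}\in C_c^\infty$ converge to $\omega^{\rm in}$ in $L^1$ as $t_0\to0$, with $L^1$ and $L^\infty$ norms not larger than those of $\omega^{\rm in}$. We denote by $\omega$ the smooth solution of \eqref{eq:NS} for $t\geq t_0$ with
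\[
\omega(t_0)=\omega^{\rm in}_{t_0}+\sum_i\Gamma_i\,b(\cdot-z_i(t_0)),
\]
and by $u$ its velocity. Then $\omega=\omega_b+\sum_i\Gamma_i\omega_i$, where
\[
\omega_b(t)=S(t,t_0)\omega^{\rm in}_{t_0},\qquad\omega_i(t)=S(t,t_0)\,b(\cdot-z_i(t_0)).
\]
The $\omega_i$ are probability densities. Set $P_t=p_{t-t_0}*b$. By Lemmas \ref{lem:scales} and \ref{lem:comp}, for $t_0\leq t\leq T$,
\begin{equation}\label{eq:P}
\omega_i(t)\prec P_t,\qquad\|\omega_i(t)\|_\infty\lesssim\ell(t)^{-2},\qquad\int_{|x|>r}P_t\dd x\lesssim t\,h(r)\quad\text{for }r\geq2\ell(t).
\end{equation}

\subsection{Long jumps}
Let $\rho(t)=\eps(t)\sqrt t/4$. Let $L^<$ be the operator with kernel $J\one_{|y|\leq\rho(t)}$, and put $J^>=J\one_{|y|>\rho(t)}$. Define $f_i$ and $m$ by
\[
\de_tf_i+u\cdot\nabla f_i+L^<f_i=0,\qquad f_i(t_0)=\omega_i(t_0),\qquad m(t)=\exp\Big(-\int_{t_0}^t\|J^>\|_1\dd t'\Big).
\]
Each $f_i$ is a probability density. The difference $g_i=\omega_i-mf_i$ vanishes at $t_0$ and solves
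\[
\de_tg_i+u\cdot\nabla g_i+Lg_i=m\,J^>*f_i .
\]
In particular $g_i\geq0$ and $\|g_i\|_1=1-m$.

\begin{lemma}\label{lem:g}
For $t_0\leq t\leq T$ one has $1-m\lesssim\eps^{17}$ and $\|K*g_i\|_\infty+\|K*\omega_b\|_\infty\lesssim\eps^6t^{-1/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:h} we have $\|J^>\|_1\leq h(\rho)\lesssim\eps^{18}/t$, and the first bound follows from \eqref{eq:int}. Next, $\|K*\omega_b\|_\infty\lesssim1\lesssim\eps^{10}t^{-1/2}$, because $t\lesssim\delta$.

Since $J$ is nonincreasing, $\|J^>\|_\infty\lesssim\rho^{-2}h(\rho)$. Let $t'<t$ and $w=S(t,t')(mJ^>*f_i)(t')$. We mark with a prime the quantities evaluated at $t'$. By the maximum principle, Lemma \ref{lem:comp} and \eqref{eq:p},
\[
\|w\|_1\leq h(\rho'),\qquad\|w\|_\infty\lesssim\frac{h(\rho')}{\max(\rho',\ell(t-t'))^{2}} .
\]
Hence \eqref{eq:BS} gives
\[
\|K*w\|_\infty\lesssim\frac{\eps'^{\,17}}{t'\,r},\qquad r:=\max\big(\sqrt{t'},\ell(t-t')\big).
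\]
We claim that $\eps'^{\,10}\lesssim r/\sqrt t$. This is clear if $t'\geq t/2$. Otherwise
\[
\eps'^{\,20}=\delta(t')\leq\delta(r^2)=r^2h(r)\leq\frac{r^2}{t-t'}\leq\frac{2r^2}t .
\]
Thus $\|K*w\|_\infty\lesssim t^{-1/2}\eps'^{\,7}/t'$. We conclude by Duhamel's formula and \eqref{eq:int}.
\end{proof}

\subsection{Self-similar variables}
Let $x=t^A\xi$ and $\tau=\log t$, and set
\[
F_i(\xi,\tau)=t\,f_i(x,t),\qquad U(\xi,\tau)=t^{1-A}u(x,t).
\]
By Lemma \ref{lem:g}, \eqref{eq:ell}, \eqref{eq:P} and \eqref{eq:BS},
\begin{equation}\label{eq:U}
U=m\sum_j\Gamma_j\,K*F_j+O(\eps^6),\qquad\|F_j\|_\infty\lesssim\eps^{-40/\sigma},\qquad\|U\|_\infty\lesssim\eps^{-20/\sigma},
\end{equation}
where the error term is uniform in $\xi$. If $\varphi(\xi,\tau)$ is smooth in $\xi$ and constant for large $|\xi|$, then
\begin{equation}\label{eq:test}
\frac{\rm d}{{\rm d}\tau}\int\varphi F_i=\int\big(\de_\tau\varphi+(U-A\xi)\cdot\nabla\varphi-\mathcal L\varphi\big)F_i,\qquad|\mathcal L\varphi(\xi)|\lesssim\eps^{20}\sup_{B(\xi,\eps/4)}|\nabla^2\varphi| .
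\end{equation}
Here $\mathcal L$ is the rescaled version of $tL^<$. Its kernel is supported in $\overline B(0,\eps/4)$ and has second moment $\int_{|y|\leq\rho}|y|^2J\dd y\leq\delta$.

\section{Uniform control of the three vortices}

\begin{proposition}\label{prop:main}
There are $T,C>0$ such that, for every $t_0\in(0,T)$, the functions $\omega_i$ satisfy \eqref{eq:conc} on $[t_0,T]$.
\end{proposition}

The proof occupies this section. Fix the constants
\[
Q=20+40/\sigma,\qquad k_*=\lceil Q\rceil+1,\qquad\kappa=4k_*+2,
\]
and take $T$ so small that $m\geq1/2$ and $4\kappa\eps\leq r_*$. Let $0\leq\chi_i\leq1$ be smooth, equal to $1$ on $B(n_i,r_*)$ and supported in $B(n_i,2r_*)$. We monitor the displacement, the spread and the escaped mass of each vortex:
\[
Y_i=\int\chi_i\,(\xi-n_i)F_i,\qquad I_i=\int\chi_i\,|\xi-n_i|^2F_i,\qquad e_i=\int_{|\xi-n_i|>\kappa\eps}F_i .
\]
At time $t_0$ the function $F_i$ is radial about $n_i$ and supported in $B(n_i,\eps^{10})$. Thus $Y_i=e_i=0$ and $I_i\leq\eps^{20}$ initially. Let $[t_0,t_1]\subset[t_0,T]$ be the largest interval on which
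\begin{equation}\tag{B}\label{B}
I_i\leq\eps^6,\qquad e_i\leq\eps^Q,\qquad i=1,2,3 .
\end{equation}
The three lemmas below hold on this interval.

Write $F_i^\flat=F_i\one_{|\xi-n_i|\leq\kappa\eps}$. By \eqref{B}, \eqref{eq:U} and \eqref{eq:BS}, the escaped mass induces a negligible velocity:
\begin{equation}\label{eq:esc}
\|K*(F_i-F_i^\flat)\|_\infty\lesssim\eps^{10}.
\end{equation}
The mass of $F_i^\flat$ and its first and second moments about $n_i$ equal $1$, $Y_i$ and $I_i$, up to errors $O(\eps^Q)$.

\subsection{Bound on the displacements}

\begin{lemma}\label{lem:Y}
One has $|Y_i|\lesssim\eps^5$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:test} to $\varphi=\chi_i(\xi-n_i)$. The escaped mass contributes $O(\eps^{Q-20/\sigma})$ and the term with $\mathcal L$ is $O(\eps^{20})$. Since $\int(K*F_i^\flat)F_i^\flat=0$, we obtain from \eqref{eq:U} and \eqref{eq:esc}
\[
\frac{{\rm d}Y_i}{{\rm d}\tau}=m\sum_{j\neq i}\Gamma_j\iint K(\xi-\eta)F_i^\flat(\xi)F_j^\flat(\eta)\dd\xi\dd\eta-A\int\xi F_i^\flat+O(\eps^6).
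\]
Expand $K$ about $n_i-n_j$. The terms of order zero cancel by \eqref{eq:Grobli}, up to $O(\eps^{17})$, and the quadratic remainder is $O(I_i+I_j)$. Hence $Y'=\mathfrak BY+O(\eps^6)$. Since $Y$ vanishes initially, Lemma \ref{lem:B} and \eqref{eq:int} give the claim.
\end{proof}

\subsection{Bound on the escaped mass}

\begin{lemma}\label{lem:e}
One has $e_i\lesssim\eps^{k_*}$.
\end{lemma}

\begin{proof}
Fix $i$, and write $F=F_i$, $R=R_i$ and $\zeta=\xi-n_i$. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$. For $1\leq k\leq k_*$ define
\[
\varphi_k=\vartheta(R/\eps-2k)\ \text{ in }B(n_i,r_*),\qquad\varphi_k=1\ \text{ elsewhere},\qquad\mu_k=\int\varphi_kF,
\]
and put $\mu_0=1$. By Lemma \ref{lem:R}, and because $\eps$ is nondecreasing,
\begin{equation}\label{eq:phi}
|\nabla\varphi_k|\lesssim\eps^{-1},\qquad|\nabla^2\varphi_k|\lesssim\eps^{-2},\qquad\de_\tau\varphi_k\leq0,\qquad W\cdot\nabla\varphi_k\leq0 .
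\end{equation}

Split $F=F^{\rm in}+F^{\rm out}$, where $F^{\rm in}$ is the restriction of $F$ to $\{R<(2k-1)\eps\}$. This set is at distance at least $\eps/2$ from the support of $\varphi_k$. On its complement we have $|\zeta|\geq\eps/2$, and $\varphi_{k-1}=1$ if $k\geq2$. Let $\mu=\int F^{\rm out}$. By \eqref{B} and Lemma \ref{lem:Y},
\begin{equation}\label{eq:mu}
\mu\leq\mu_{k-1},\qquad\mu\lesssim\frac{I_i}{\eps^{2}}+e_i\lesssim\eps^4,\qquad\Big|\int\zeta F^{\rm in}\Big|\lesssim|Y_i|+\frac{I_i}\eps\lesssim\eps^5 .
\end{equation}

We now evaluate the velocity at a point $\xi\in\operatorname{supp}\nabla\varphi_k$. For $j\neq i$, Taylor's formula, Lemma \ref{lem:Y} and \eqref{eq:esc} give $K*F_j=K(\xi-n_j)+O(\eps^5)$. For $F^{\rm in}$ we use $K(\zeta)=\ii/(2\pi\bar\zeta)$ and the identity
\[
\frac1{\zeta-\zeta'}=\frac1\zeta+\frac{\zeta'}{\zeta^2}+\frac{\zeta'^2}{\zeta^2(\zeta-\zeta')} .
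\]
Here $|\zeta|\gtrsim\eps$ and $|\zeta-\zeta'|\gtrsim\eps$, so \eqref{eq:mu} gives
\[
|K*F^{\rm in}-K(\zeta)|\lesssim\frac\mu\eps+\frac{\eps^5}{\eps^2}+\frac{I_i}{\eps^3}\lesssim\eps^3 .
\]
Together with \eqref{eq:U} and $1-m\lesssim\eps^{17}$, this shows that
\[
U-A\xi=mW+m\Gamma_i\,K*F^{\rm out}+O(\eps^3)\qquad\text{on }\operatorname{supp}\nabla\varphi_k .
\]

Insert this in \eqref{eq:test}. Only $F^{\rm out}$ contributes to the right-hand side, since $\varphi_k$ vanishes within distance $\eps/4$ of the support of $F^{\rm in}$. We drop the two nonpositive terms in \eqref{eq:phi}, and we apply \eqref{eq:sym} to $F^{\rm out}$. This yields
\[
\frac{{\rm d}\mu_k}{{\rm d}\tau}\leq C\big(\eps^{-2}\mu^2+\eps^2\mu+\eps^{18}\mu\big)\leq C\eps^2\mu_{k-1}.
\]
Since $\mu_k$ vanishes initially, \eqref{eq:int} gives $\mu_k\lesssim\eps^k$ by induction on $k$. Finally $\varphi_{k_*}=1$ where $|\zeta|>\kappa\eps$, so $e_i\leq\mu_{k_*}$.
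\end{proof}

\subsection{Bound on the spread}

\begin{lemma}\label{lem:I}
One has $I_i\lesssim\eps^7$.
\end{lemma}

\begin{proof}
We return to the original variables. Let $N\geq0$ be radial, nonincreasing and smooth away from the origin, with $N(x)=-\log|x|$ for $|x|\leq1/2$ and $N(x)=0$ for $|x|\geq1$. The function $N+\log|\cdot|$ is smooth, with bounded first and second derivatives. For a kernel $G$ we write
\[
G[f,g]=\iint G(x-y)f(x)g(y)\dd x\dd y,\qquad G[f]=G[f,f].
\]
Set $\tilde\omega=\sum_i\Gamma_i\omega_i$. By \eqref{eq:P} and \eqref{eq:Riesz}, the energy defects $D_i=N[P_t]-N[\omega_i]$ are nonnegative. Let $\omega_i^\flat$ be the restriction of $mf_i$ to $B(z_i,\kappa\eps\sqrt t)$. By Lemma \ref{lem:g} and \eqref{B},
\begin{equation}\label{eq:flat}
0\leq\omega_i^\flat\leq\omega_i,\qquad\|\omega_i-\omega_i^\flat\|_1\lesssim\eps^{17}.
\end{equation}

\smallskip
$\diamond$ \emph{The dissipation kernel.} Split $L=L_0+L_1$, where $L_0$ has kernel $J\one_{|y|\leq1}$. The mean of $\log|x+\cdot|$ on the circle of radius $r$ is $\log\max(|x|,r)$. Therefore
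\[
L_0(-\log|\cdot|)=N_L,\qquad N_L(x):=\int_{|y|\leq1}\log^+\!\Big(\frac{|y|}{|x|}\Big)J(y)\dd y .
\]
This kernel is nonnegative, radial, nonincreasing and integrable, and $L_0N-N_L$ is bounded. For $r\leq1/2$ the formula gives
\[
N_L(x)\leq|\log r|\,h(r)\quad\text{if }|x|\geq r,\qquad\int_{|x|<r}N_L\dd x\lesssim|\log r|\,r^2h(r).
\]
We take $r=\ell(t)$, for which $h(r)=1/t$ and $|\log r|\lesssim|\log t|$. By \eqref{eq:P},
\begin{equation}\label{eq:sup}
\|N*\omega_i\|_\infty\lesssim|\log t|,\qquad\|N_L*\omega_i\|_\infty\lesssim\frac{|\log t|}t .
\end{equation}
The same bounds hold for $P_t$. Since $L_1$ is bounded on $L^1$, we deduce that
\[
\int(N*f)Lf=N_L[f]+O(|\log t|)\qquad\text{for }f=\tilde\omega\text{ and }f=P_t .
\]

\smallskip
$\diamond$ \emph{The energy balance.} The transport term contributes $2\int u\cdot\nabla(N*\tilde\omega)\,\tilde\omega$ to the derivative of $N[\tilde\omega]$. We split $u=K*\tilde\omega+u_b$, with $u_b=K*\omega_b$. The first field is pointwise orthogonal to $(\nabla\log|\cdot|)*\tilde\omega$. In its contribution we may thus replace $N$ by $N+\log|\cdot|$, and the result is $O(1)$ by \eqref{eq:sym}. The field $u_b$ is uniformly log-Lipschitz, so its contribution is
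\[
\iint\big(u_b(x)-u_b(y)\big)\cdot\nabla N(x-y)\,\tilde\omega(x)\tilde\omega(y)\dd x\dd y=O\big(1+N[\,|\tilde\omega|\,]\big)=O(|\log t|).
\]
Consequently
\[
\frac{\rm d}{{\rm d}t}N[\tilde\omega]=-2N_L[\tilde\omega]+O(|\log t|),\qquad\frac{\rm d}{{\rm d}t}N[P_t]=-2N_L[P_t]+O(|\log t|).
\]
By \eqref{eq:Riesz} we have $N_L[\omega_i]\leq N_L[P_t]$. For $i\neq j$, the supports of $\omega_i^\flat$ and $\omega_j^\flat$ are at distance comparable to $\sqrt t$. Hence \eqref{eq:flat} and \eqref{eq:sup} give
\[
N_L[\omega_i,\omega_j]\lesssim|\log t|\,h(\sqrt t)+\eps^{17}\frac{|\log t|}t\lesssim\frac{\eps^{16}}t .
\]
Since $t\lesssim\eps^{20}$, also $|\log t|\lesssim\eps^{16}/t$, and we arrive at
\begin{equation}\label{eq:energy}
\frac{\rm d}{{\rm d}t}\Big(N[\tilde\omega]-\sum_i\Gamma_i^2N[P_t]\Big)\geq-C\frac{\eps^{16}}t .
\end{equation}

\smallskip
$\diamond$ \emph{The interaction energy.} The quantity differentiated in \eqref{eq:energy} equals
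\[
X-\sum_i\Gamma_i^2D_i,\qquad X:=\sum_{i\neq j}\Gamma_i\Gamma_j\,N[\omega_i,\omega_j].
\]
By \eqref{eq:flat}, \eqref{eq:sup} and Taylor's formula, for $i\neq j$,
\[
N[\omega_i,\omega_j]=-\log\sqrt t-\log|n_i-n_j|+O\big(|Y_i|+|Y_j|+I_i+I_j+\eps^{16}\big).
\]
The terms with $\log\sqrt t$ cancel in $X$, because $\sum_{i\neq j}\Gamma_i\Gamma_j=0$. By Lemma \ref{lem:Y}, $X$ is therefore constant up to $O(\eps^5)$. The defects vanish at $t_0$, so integrating \eqref{eq:energy} with \eqref{eq:int} gives
\begin{equation}\label{eq:D}
0\leq D_i\lesssim\eps^5 .
\end{equation}

\smallskip
$\diamond$ \emph{From energy to concentration.} Let $c_i(r)=\one_{B(0,r)}[\omega_i]$ and $c(r)=\one_{B(0,r)}[P_t]$. Both are nondecreasing in $r$, and $c_i\leq c$ by \eqref{eq:Riesz}. With $r_0=\eps^4\sqrt t$, the layer cake formula gives
\[
D_i=\int_0^1\big(c(r)-c_i(r)\big)|N'(r)|\dd r\geq\int_{r_0/2}^{r_0}\big(c(r)-c_i(r)\big)\frac{{\rm d}r}r\geq\big(c(r_0/2)-c_i(r_0)\big)\log2 .
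\]
By \eqref{eq:ell} we have $r_0/4\geq2\ell(t)$. Hence \eqref{eq:P} and \eqref{eq:h} give $1-c(r_0/2)\lesssim t\,h(r_0/4)\lesssim\eps^{12}$. Together with \eqref{eq:D}, this shows that $1-c_i(r_0)\lesssim\eps^5$. Since $mf_i\leq\omega_i$, we obtain
\[
\iint|\xi-\eta|^2F_i^\flat(\xi)F_i^\flat(\eta)\dd\xi\dd\eta\leq\eps^8+(2\kappa\eps)^2m^{-2}\big(1-c_i(r_0)\big)\lesssim\eps^7 .
\]
The left-hand side equals $2I_i-2|Y_i|^2+O(\eps^Q)$, and $|Y_i|^2\lesssim\eps^{10}$.
\end{proof}

\subsection{Closing the bootstrap}
Since $k_*\geq Q+1$, Lemmas \ref{lem:e} and \ref{lem:I} improve both inequalities in \eqref{B} by a factor $C\eps$. The constant does not depend on $t_0$, so $C\eps(T)\leq1/2$ for a suitable $T$. By continuity $t_1=T$. Then \eqref{eq:flat} holds on $[t_0,T]$, and Proposition \ref{prop:main} follows.\qed

\section{Proof of the main results}

\subsection{Construction of the burst}

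\begin{proof}[Proof of Theorem \ref{thm:burst}]
We let $t_0\to0$. The approximating solutions are bounded in $L^1$. On compact subintervals of $(0,\infty)$, they and their components are bounded in $L^\infty$ by \eqref{eq:P}. By Lemma \ref{lem:reg} the solutions are also bounded there in every $H^k$. The equations give equicontinuity in time in the sense of distributions.

Along a subsequence, $\omega$ and $u$ therefore converge locally uniformly on $\R^2\times(0,\infty)$, and $\omega_b(t)$ and $\omega_i(t)$ converge weakly-$*$ in $L^\infty$ for every $t>0$. The limit solves \eqref{eq:NS} and, by Lemma \ref{lem:reg}, belongs to $C((0,\infty);L^1\cap L^\infty)$. The bounds on the components and \eqref{eq:conc} pass to the limit.

It remains to identify the datum. By \eqref{eq:conc}, $\omega_i(t)\to\delta_0$ as $t\to0$. Let $\varphi\in C_c^\infty$. For the approximating solutions, $\|u\|_{L^1(\operatorname{supp}\varphi)}\leq C_\varphi\|\omega\|_1$, and hence
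\[
\Big|\frac{\rm d}{{\rm d}t}\int\varphi\,\omega_b\Big|\leq\|\nabla\varphi\|_\infty\|\omega_b\|_\infty\|u\|_{L^1(\operatorname{supp}\varphi)}+\|L\varphi\|_\infty\|\omega_b\|_1\leq C_\varphi .
\]
In the limit this gives $\omega_b(t)\to\omega^{\rm in}$ weakly-$*$ as $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
For $a\in(0,1)$, let $(\Gamma_1,\Gamma_2,\Gamma_3)$ be the multiple of $(1,a,-a/(1+a))$ with sum $\Gamma$. It satisfies the first condition in \eqref{eq:Grobli}. Theorem \ref{thm:burst}, with $\omega^{\rm in}=0$, gives a solution with datum $\Gamma\delta_0$ and
\[
\sup_{t>0}\|\omega(t)\|_1=\lim_{t\to0}\|\omega(t)\|_1=\sum_i|\Gamma_i|=|\Gamma|\Big(1+\frac{2a}{1+a+a^2}\Big).
\]
This number is strictly increasing in $a$ and tends to $|\Gamma|$ as $a\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
Let $\omega$ be given by Theorem \ref{thm:burst} for $L=(-\Delta)^s$ and $\omega^{\rm in}=0$. Define $\lambda$ by $\nu=\lambda^{1-s}$, and set $\omega^\nu(x,t)=\lambda\,\omega(\lambda^Ax,\lambda t)$. This is a solution with viscosity $\nu$ and datum $\Gamma\delta_0$. Since $z_i(\lambda t)=\lambda^Az_i(t)$, it satisfies \eqref{eq:conc} for $t\leq T/\lambda$, with $\eps(\lambda t)$ in place of $\eps(t)$. It remains to let $\lambda\to0$.
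\end{proof}

\subsection{Uniqueness without excess of vorticity}

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
After a reflection we may assume $\Gamma>0$. Since $\omega(t)\to\Gamma\delta_0$ and $\|\omega(t)\|_1\leq\Gamma$, the negative part of $\omega(t)$ tends to zero in $L^1$ as $t\to0$, and no mass escapes to infinity. The $L^1$ norm of the negative part does not increase in time. Hence $\omega\geq0$, its mass is $\Gamma$, and it converges to $\Gamma\delta_0$ against bounded continuous functions. By Lemma \ref{lem:comp} we have $\omega(t)\prec\Gamma p_{t-t'}$ for $0<t'<t$. Letting $t'\to0$ gives
\begin{equation}\label{eq:prec}
\omega(t)\prec\Gamma p_t .
\end{equation}

Fix $t>0$. Let $\varphi_R(x)=R^2(1-e^{-|x|^2/R^2})$ and $\Phi_R(t')=p_{t-t'}*\varphi_R$. Testing \eqref{eq:NS} with $\Phi_R$ and using \eqref{eq:sym}, we find
\[
\int\varphi_R\big(\omega(t)-\Gamma p_t\big)=\frac12\int_0^t\!\!\iint K(x-y)\cdot\big(\nabla\Phi_R(x)-\nabla\Phi_R(y)\big)\,\omega(x)\omega(y)\dd x\dd y\dd t' .
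\]
As $R\to\infty$, the Hessian $\nabla^2\Phi_R$ stays bounded and converges pointwise to $2\,{\rm Id}$. Since $K(x-y)\cdot(x-y)=0$, the right-hand side tends to zero by dominated convergence. The left-hand side equals
\[
\int_0^\infty2re^{-r^2/R^2}\Big(\int_{B(0,r)}\big(\Gamma p_t-\omega(t)\big)\dd x\Big)\dd r ,
\]
and the inner integral is nonnegative by \eqref{eq:prec}. By monotone convergence it vanishes for every $r$.

Thus $\omega(t)$ and $\Gamma p_t$ have the same mass in every centered disk. By \eqref{eq:prec}, each such disk maximizes $\int_E\omega(t)$ among the sets $E$ of the same area. It follows that $\omega(t)$ is radial and nonincreasing, and therefore $\omega(t)=\Gamma p_t$.
\end{proof}

\subsection*{AI usage statement}
This paper, including its proofs, was produced by an AI system. It has not been checked by a human referee or by a proof assistant.

\end{document}
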